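\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title[Singular sets of polar $\RCD$ spaces]{The Hausdorff dimension of the singular set of polar $\RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Cheeger and Colding asked whether the singular set of a collapsed Ricci limit space has Hausdorff codimension at least one. Pan and Wei showed that it need not. We prove that it does on every polar space, and more generally on every polar $\RCD(K,N)$ space. Such a space is countably $\calH^n$-rectifiable, where $n$ is the essential dimension, and its measure is equivalent to $\calH^n$. We also prove that, on an arbitrary $\RCD(K,N)$ space, the measure has a positive finite $n$-density at all $n$-regular points outside a set of dimension $n-2$, and that this bound is sharp. Both results come from an $\eps$-regularity theorem which needs no non-collapsing assumption.
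\end{abstract}
\maketitle

\section{Introduction}
The structure theory of Ricci limit spaces was founded by Cheeger and Colding \cite{CC1,CC2,CC3}. For a non-collapsed limit of $n$-manifolds, it gives a complete picture in terms of the Hausdorff measure. The limit measure is a multiple of $\calH^n$, the space is countably $\calH^n$-rectifiable, and the singular set has dimension at most $n-2$. In the collapsed case the corresponding statements hold up to sets which are null for the limit measure $m$. By Colding and Naber \cite{CN}, there is an integer $n$, the \emph{essential dimension}, such that the set $\calR_n$ of points whose only tangent cone is $\R^n$ has full measure. This theory now extends to $\RCD(K,N)$ spaces \cite{MN,BS,DPG}.

However, an $m$-null set may be large from the metric point of view. The first part of the following question goes back to \cite[p.~408]{CC1}, where it is formulated with $\dim_HX$ in place of $n$.

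\begin{quest}\label{quest:main}
Let $(X,d,m)$ be a Ricci limit space, or an $\RCD(K,N)$ space, of essential dimension $n$. Is $\dim_H(X\setminus\calR_n)\leq n-1$? Is $X$ countably $\calH^n$-rectifiable, with $m$ equivalent to $\calH^n$?
\end{quest}

Without a further assumption the answer is negative: Pan and Wei \cite{PW} constructed limits with $n=2$ whose singular set has arbitrarily large dimension. The class which Cheeger and Colding singled out for dimension estimates is that of \emph{polar} spaces. A point $y$ of a metric space $Y$ is a \emph{pole} if every point of $Y$ lies on a ray issuing from $y$. We call $x\in X$ \emph{polar} if the base point of every tangent cone at $x$ is a pole, and we call $X$ polar if all its points are. This holds, for example, if all tangent cones are metric cones.

For polar limit spaces, Cheeger and Colding proved that the points at which no tangent cone splits $\R^{k+1}$ form a set of dimension at most $k$, and that $\dim_HX$ is an integer (\cite[\S4]{CC1}, \cite[\S1]{CC2}). Their stratification does not control the singular points at which \emph{some} tangent cone is $\R^n$. In the non-collapsed case volume monotonicity rules out such points, but under collapse a Euclidean tangent cone does not force regularity \cite{Men}. To our knowledge, Question \ref{quest:main} has remained open for polar spaces, even when all tangent cones are metric cones. Our first theorem answers it for this class.

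Let $\calR_n^*$ be the set of $x\in\calR_n$ at which the density
\[
\theta(x):=\lim_{r\to0}\frac{m(B_r(x))}{\omega_nr^n}
\]
exists and belongs to $(0,\infty)$. This set was introduced by Ambrosio, Honda and Tewodrose \cite{AHT}.

\begin{thm}[Corollary \ref{cor:polar}]\label{thm:polar}
Let $(X,d,m)$ be a polar $\RCD(K,N)$ space of essential dimension $n\geq2$. Then
\[
\dim_H(X\setminus\calR_n^*)\leq n-1.
\]
Moreover $X$ is countably $\calH^n$-rectifiable, $\dim_HX=n$, and $m=\theta\calH^n$ on $X$. If $\R^n$ is the only tangent cone of $X$ which splits $\R^{n-1}$, then $\dim_H(X\setminus\calR_n^*)\leq n-2$.
\end{thm}

\begin{rem}
The two bounds are attained by a half-space and by the product of $\R^{n-2}$ with a two-dimensional cone. The proof applies to the set of polar points of an arbitrary $\RCD(K,N)$ space (Theorem \ref{thm:main}). Thus a failure of Question \ref{quest:main} can only be caused by non-polar points. Spaces with $n=1$ are classified in \cite{KL}, and we do not consider them.
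\end{rem}

Regular points are polar, so we also obtain a result without any assumption on $X$.

\begin{thm}[Corollary \ref{cor:regular} and Proposition \ref{prop:example}]\label{thm:regular}
Let $(X,d,m)$ be an $\RCD(K,N)$ space of essential dimension $n\geq2$. Then
\[
\dim_H(\calR_n\setminus\calR_n^*)\leq n-2.
\]
The whole set $\calR_n$ is countably $\calH^n$-rectifiable, and $m$ and $\calH^n$ have the same null sets in $\calR_n$. For every $n\geq3$, the bound $n-2$ is attained by a compact Ricci limit space.
\end{thm}

The closest earlier results are the following. It is shown in \cite{AHT} that $m(\calR_n\setminus\calR_n^*)=0$, and that $m$ and $\calH^n$ are equivalent on $\calR_n^*$. Antonelli, Brena and Pasqualetto \cite{ABP} proved that total variations of BV functions are concentrated on $\calR_n^*$. Recently Ren \cite{Ren} proved that a Ricci limit space has no regular point of dimension less than $n$. These results give no bound on the Hausdorff dimension of $\calR_n\setminus\calR_n^*$.

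Both theorems rest on an $\eps$-regularity theorem. Its classical form is false under collapse, since a limit space may have no manifold point at all \cite{HNW}; see also the discussion in \cite{BD}, where the topology in the case $n=2$ is determined. We show that it survives outside a set of small content in any dimension above $n-2$.

\begin{thm}[Theorem \ref{thm:eps}]\label{thm:epsintro}
Let $X$ have essential dimension $n\geq2$, and let $B_r(p)$ be $\delta(N,\eps)$-Euclidean in the sense of Definition \ref{def:euclidean}. Then $B_r(p)$ is covered by a subset of $\calR_n^*$ which is $(1+\eps)$-bi-Lipschitz to a subset of $\R^n$, and by balls whose radii satisfy
\[
\sum_ir_i^{\,n-2+\eps}\leq\eps\, r^{n-2+\eps}.
\]
\end{thm}

The proof uses a stopping time for the Hessian of a splitting map, a technique which comes from \cite{CC3} and was used with weights in \cite{BPS2,BNS}. By itself this only estimates the measure $m$ of the stopping balls. The lower semicontinuity of the essential dimension, due to Kitabeppu \cite{Kit}, shows that the space stays almost Euclidean down to the stopping radius, and this turns the estimate into one for the radii. In Section \ref{sec:polar} we combine it with a quantitative form of the dimension reduction for poles in \cite[\S4]{CC1}.

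\section{Preliminaries}
\subsection{$\RCD$ spaces}
Throughout, $(X,d,m)$ is an $\RCD(K,N)$ space with $K\leq0$, $1<N<\infty$ and $\operatorname{supp}m=X$. We use the Bishop--Gromov inequality, the compactness and stability of this class under pointed measured Gromov--Hausdorff (pmGH) convergence \cite{GMS}, and the Poincar\'e inequality \cite{Raj}
\begin{equation}\label{eq:PI}
\fint_{B_s(x)}|f-f_{x,s}|\,dm\leq C(N)\,s\fint_{B_{2s}(x)}|\nabla f|\,dm\qquad(s^2|K|\leq1).
\end{equation}
Here $f_{x,s}$ is the mean of $f$ on $B_s(x)$. When we pass to a limit, measures are normalized so that the unit ball at the base point has mass one.

\subsection{Tangent cones and regular sets}
Put $X_{x,r}:=(X,d/r,x)$. Fix a distance which induces the pointed Gromov--Hausdorff convergence of proper length spaces. Two pointed spaces are \emph{$\tau$-close} if their distance is less than $\tau$. A space \emph{splits $\R^l$} if it is isometric to a product $\R^l\times Z$. A tangent cone at $x$ is a limit of $X_{x,r_i}$ with $r_i\to0$.

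\begin{thm}[\cite{MN,BS}, {\cite[Theorem 4.1]{AHT}}]\label{thm:structure}
If $X$ is not a point, there is an integer $n\in[1,N]$, the essential dimension, with $m(X\setminus\calR_n^*)=0$. On $\calR_n^*$ we have $m=\theta\calH^n$.
\end{thm}

\begin{thm}[\cite{Kit}]\label{thm:lsc}
The essential dimension is the largest $k$ with $\calR_k\neq\emptyset$. It is lower semicontinuous under pmGH convergence of $\RCD(K,N)$ spaces.
\end{thm}

By the splitting theorem \cite{G1}, an $\RCD(0,N)$ space $Y$ is isomorphic, as a metric measure space, to $\R^l\times Y'$. Here $Y'$ contains no line, and is a point or an $\RCD(0,N-l)$ space. We call $l$ the \emph{rank} of $Y$. By an \emph{$n$-limit} we mean a pmGH limit of $\RCD(K_i,N)$ spaces of essential dimension $n$ with $K_i\to0$.

\begin{lem}\label{lem:rank}
Let $Y$ be an $\RCD(0,N)$ space of rank $l$.
\begin{enumerate}
\item If $Y$ contains an isometric copy of a $j$-dimensional normed space, then $l\geq j$.
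\item If $Y$ is an $n$-limit and $l\geq n$, then $Y$ is $\R^n$ with a multiple of the Lebesgue measure.
\end{enumerate}
\end{lem}
\begin{proof}
A line in $\R^l\times Y'$ projects to a line or a constant in $Y'$, hence to a constant. A normed space is a union of lines through one point, so its copy lies in a single slice $\R^l\times\{y'\}$. This gives (1). If $Y'$ is not a point, it has a regular point by Theorem \ref{thm:structure}. Then $Y$ has a regular point of dimension greater than $l$. So (2) follows from Theorem \ref{thm:lsc}.
\end{proof}

From now on $X$ has essential dimension $n\geq2$.

\begin{defn}\label{def:euclidean}
A ball $B_r(x)$ is \emph{$\delta$-Euclidean} if $r^2|K|\leq\delta$ and $X_{x,r}$ is $\delta$-close to $(\R^n,0)$.
\end{defn}

By compactness and Lemma \ref{lem:rank}, the normalized measures of such rescaled spaces also converge to the Lebesgue measure as $\delta\to0$.

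\subsection{Splitting maps}
For a harmonic Lipschitz map $u=(u_1,\dots,u_n)$, put
\[
A^u:=\big(\langle\nabla u_a,\nabla u_b\rangle\big)_{a,b},\qquad |\Hess u|^2:=\sum_a|\Hess u_a|^2.
\]
By \cite{G2}, the entries of $A^u$ are locally Sobolev and
\begin{equation}\label{eq:gradgram}
|\nabla A^u|\leq C(N)\operatorname{Lip}(u)\,|\Hess u|.
\end{equation}

\begin{thm}[{\cite[\S1.3]{BPS1}}]\label{thm:split}
There is $L=L(N)$ with the following property. For every $\sigma>0$ there is $\delta>0$ such that, if $B_1(p)$ is $\delta$-Euclidean, then there is a harmonic $L$-Lipschitz map $u:B_5(p)\to\R^n$ with
\[
\fint_{B_5(p)}\big(|\Hess u|^2+|A^u-I|\big)\,dm\leq\sigma.
\]
\end{thm}

\subsection{Convergence results}
\begin{prop}\label{prop:limit}
Let $(X_i,x_i)$ converge to an $n$-limit $(Y,y)$, and let $R_i\to\infty$. Let $u_i:B_{R_i}(x_i)\to\R^n$ be harmonic and uniformly Lipschitz, with $u_i(x_i)=0$. Assume that
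\[
\fint_{B_R(x_i)}|A^{u_i}-I|\,dm_i\to0\quad\text{for every }R\geq1.
\]
Then $Y$ is $\R^n$ with a multiple of the Lebesgue measure, and a subsequence of $u_i$ converges locally uniformly to a linear isometry.
\end{prop}
\begin{proof}
A subsequence converges locally uniformly to a Lipschitz map $u$. By \cite[Theorem 4.4]{AH}, $u$ is harmonic and the convergence is locally strong in $W^{1,2}$. Hence $A^u=I$. An $\RCD(0,N)$ space carrying $n$ harmonic functions with orthonormal gradients splits $\R^n$ \cite[Lemma 1.21]{ABS}. So $Y=\R^n$ by Lemma \ref{lem:rank}. A Lipschitz harmonic map on $\R^n$ is affine, and $A^u=I$ makes it an isometry.
\end{proof}

Arguing by contradiction, we obtain the following quantitative form.

\begin{cor}\label{cor:onescale}
For $\zeta>0$ there is $R=R(N,\zeta)\geq2$ with the following property. Let $s^2|K|\leq1/R$, and let $u:B_{Rs}(x)\to\R^n$ be harmonic and $L$-Lipschitz. Assume $\fint_{B_t(x)}|A^u-I|\,dm\leq1/R$ for all $t\in[s,Rs]$. Then
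\begin{gather}
\big||u(y)-u(x)|-d(x,y)\big|\leq\zeta s\quad\text{whenever }d(x,y)\leq s,\label{eq:iso}\\
m(B_{s/2}(x))\geq2^{-n-\zeta}\,m(B_s(x)).\label{eq:vol}
\end{gather}
\end{cor}

\section{The singular set in an almost Euclidean ball}
\begin{thm}\label{thm:eps}
For $\eps\in(0,1)$ there is $\delta=\delta(N,\eps)>0$ such that every $\delta$-Euclidean ball $B_r(p)$ has a subset $G$ with the following properties.
\begin{enumerate}
\item $B_r(p)\setminus G$ is covered by countably many balls whose radii satisfy $\sum_ir_i^{\,n-2+\eps}\leq\eps r^{n-2+\eps}$.
\item $G$ is $(1+\eps)$-bi-Lipschitz to a subset of $\R^n$.
\item $G\subset\calR_n^*$, and for $x\in G$,
\[
\left|\frac{\theta(x)\,\omega_nr^n}{m(B_r(p))}-1\right|\leq\eps.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Put $\alpha:=\eps/4$. Constants $c$, $C$ depend only on $N$ and $\eps$ unless indicated. We choose parameters in the following order: a small $\zeta\leq\eps/2$, the number $R=R(N,\zeta)$ of Corollary \ref{cor:onescale}, a small $\eta\leq\zeta$, a small $\sigma\leq\eta$, and finally $\delta$.

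Rescale so that $r=1/(4R)$ and $m(B_1(p))=1$. If $\delta$ is small enough, then $|K|\leq1/R$ and Theorem \ref{thm:split} applies to $B_1(p)$. Let $u:B_5(p)\to\R^n$ be the resulting map, and write $A:=A^u$. For $x\in B_r(p)$ define
\[
r_x:=\sup\Big\{s\in(0,1]\;;\;s^2\fint_{B_s(x)}|\Hess u|^2\,dm>\eta^2s^{2\alpha}\Big\},\qquad\sup\emptyset:=0,
\]
and set $G:=\{x\in B_r(p)\;;\;r_x=0\}$. The Bishop--Gromov inequality gives $m(B_s(x))\geq cs^N$ for $s\leq1$. Hence $r_x^N\leq C\sigma/\eta^2$, and we take $\sigma$ so small that $r_x\leq r$ for all $x$.

\smallskip
\underline{Step 1: Scales above $r_x$.} Let $0<s\leq1/2$ and $s\geq r_x$. Since $r_x<2s\leq1$, (\ref{eq:PI}) and (\ref{eq:gradgram}) give
\begin{equation}\label{eq:osc}
\fint_{B_s(x)}|A-A_{x,s}|\,dm\leq Cs\Big(\fint_{B_{2s}(x)}|\Hess u|^2\,dm\Big)^{1/2}\leq C\eta s^\alpha.
\end{equation}
By doubling, $|A_{x,s'}-A_{x,s}|\leq C\eta s^\alpha$ for $s'\in[s/2,s]$. Also $|A_{x,t}-I|\leq C\sigma$ for $t\in[1/4,1/2]$. Summing over the dyadic scales between $s$ and $1/2$, we obtain
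\begin{equation}\label{eq:gram}
\fint_{B_s(x)}|A-I|\,dm\leq C\eta.
\end{equation}
Choose $\eta$ so that the right-hand side is at most $1/R$. Since $2Rr=1/2$, Corollary \ref{cor:onescale} shows that (\ref{eq:iso}) and (\ref{eq:vol}) hold at $x$ for every $s\in(0,2r]$ with $s\geq r_x$.

For $x\in G$ we may take $s=d(x,y)$ in (\ref{eq:iso}). Thus
\begin{equation}\label{eq:bilip}
(1-\zeta)d(x,y)\leq|u(y)-u(x)|\leq(1+\zeta)d(x,y)\qquad(x\in G,\ y\in B_{2r}(x)).
\end{equation}
This proves (2).

\smallskip
\underline{Step 2: The covering.} Let $r_x>0$. Choose $s_x\in(r_x/2,r_x]$ in the set which defines $r_x$. Take $j\geq1$ with $2^js_x\in(r,2r]$, and apply (\ref{eq:vol}) at the scales $2s_x,\dots,2^js_x$. We obtain
\[
m(B_{s_x}(x))\geq\Big(\frac{s_x}{2r}\Big)^{n+\zeta}m(B_r(x))\geq c(N,R)\,s_x^{\,n+\zeta}.
\]
Since $2\alpha+\zeta\leq\eps$ and $s_x\leq1$, it follows that
\[
\int_{B_{s_x}(x)}|\Hess u|^2\,dm\geq\eta^2s_x^{2\alpha-2}\,m(B_{s_x}(x))\geq c(N,R)\,\eta^2s_x^{\,n-2+\eps}.
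\]
By Vitali's lemma, there are disjoint balls $B_{s_i}(x_i)$ of this kind such that the balls $B_{5s_i}(x_i)$ cover $B_r(p)\setminus G$. Therefore
\[
\sum_i(5s_i)^{n-2+\eps}\leq\frac{C(N,R)}{\eta^2}\int_{B_5(p)}|\Hess u|^2\,dm\leq C(N,R)\frac{\sigma}{\eta^2}.
\]
For small $\sigma$ this is at most $\eps r^{n-2+\eps}$, which proves (1).

\smallskip
\underline{Step 3: Points of $G$ are regular.} Fix $x\in G$. By (\ref{eq:osc}) and (\ref{eq:gram}), $A_{x,s}$ converges as $s\to0$ to a symmetric matrix $A_x$, with $|A_x-A_{x,s}|\leq C\eta s^\alpha$ and $|A_x-I|\leq C\eta$. Put
\[
v:=A_x^{-1/2}(u-u(x)),\qquad\rho:=|v|.
\]
The map $v$ is harmonic and Lipschitz, and $A^v=A_x^{-1/2}AA_x^{-1/2}$. Hence
\begin{equation}\label{eq:holder}
\fint_{B_s(x)}|A^v-I|\,dm\leq C\eta s^\alpha\qquad(0<s\leq1/2).
\end{equation}
For any $s_i\to0$, Proposition \ref{prop:limit} applies to the maps $v/s_i$ on $X_{x,s_i}$. So $x\in\calR_n$, and
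\begin{equation}\label{eq:rho}
\lim_{y\to x}\frac{\rho(y)}{d(x,y)}=1.
\end{equation}
By (\ref{eq:bilip}) we also have $|\rho-d(x,\cdot)|\leq C\zeta\, d(x,\cdot)$ on $B_{2r}(x)$. We take $\zeta$ so small that $d(x,\cdot)/2\leq\rho\leq2d(x,\cdot)$ there.

\smallskip
\underline{Step 4: The density.} Fix a smooth $\psi\geq0$ with $\psi=1$ on $[0,1/4]$ and $\psi=0$ on $[1,\infty)$. For $0<s\leq r/2$ put
\[
J(s):=s^{-n}\int_{B_{2r}(x)}\psi(\rho^2/s^2)\,dm.
\]
The integrand vanishes outside $B_{2s}(x)$ and equals $1$ on $B_{s/4}(x)$. By doubling,
\begin{equation}\label{eq:Jlower}
J(s)\geq c\,s^{-n}m(B_{2s}(x)).
\end{equation}
Below, integrals are over $B_{2r}(x)$, and $\psi$, $\psi'$ are evaluated at $\rho^2/s^2$. Differentiation gives
\[
sJ'(s)=-s^{-n}\int\Big(n\psi+2\psi'\,\frac{|v|^2}{s^2}\Big)\,dm.
\]
Testing $\Delta v_a=0$ with the compactly supported function $v_a\psi$ and summing over $a$, we get
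\[
0=\int\Big(\psi\tr A^v+2\psi'\,\frac{\langle A^vv,v\rangle}{s^2}\Big)\,dm.
\]
Therefore
\[
sJ'(s)=s^{-n}\int\Big(\psi\tr(A^v-I)+2\psi'\,\frac{\langle(A^v-I)v,v\rangle}{s^2}\Big)\,dm.
\]
By (\ref{eq:holder}) and (\ref{eq:Jlower}), $|sJ'(s)|\leq C\eta s^\alpha J(s)$. Thus $J(0):=\lim_{s\to0}J(s)$ exists in $(0,\infty)$, and
\begin{equation}\label{eq:J}
\big|\log J(0)-\log J(r/2)\big|\leq C\eta.
\end{equation}
Put $c_\psi:=\int_{\R^n}\psi(|\xi|^2)\,d\xi$. Since $x\in\calR_n$, (\ref{eq:rho}) implies $s^nJ(s)/m(B_s(x))\to c_\psi/\omega_n$. Hence $\theta(x)=J(0)/c_\psi$ exists and is positive and finite.

Finally, replacing $\rho$ by $d(x,\cdot)$ in $J(r/2)$ causes an error of at most $C\zeta r^{-n}m(B_r(p))$. After this replacement, the ratio of $J(r/2)$ to $c_\psi m(B_r(p))/(\omega_nr^n)$ tends to $1$ as $\delta\to0$, uniformly in $x$. Together with (\ref{eq:J}), this proves (3) when $\zeta$ and $\delta$ are small.
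\end{proof}

\section{Hausdorff dimension on polar spaces}\label{sec:polar}
Fix $\eps_0\in(0,1)$. In this section a \emph{chart} is a subset of $\calR_n^*$ which is $(1+\eps_0)$-bi-Lipschitz to a subset of $\R^n$.

\begin{defn}
For $k\in\{n-2,n-1\}$, let $\calP_k$ be the set of polar points $x$ such that every tangent cone at $x$ which splits $\R^{k+1}$ is isometric to $\R^n$.
\end{defn}

By Lemma \ref{lem:rank}, $\calP_{n-1}$ is the set of all polar points. Clearly $\calR_n\subset\calP_{n-2}$. The main result of this section is the following.

\begin{thm}\label{thm:main}
For $k\in\{n-2,n-1\}$, the set $\calP_k$ is contained in the union of countably many charts and a set of Hausdorff dimension at most $k$.
\end{thm}

\begin{defn}
Let $E\subset X$, $x\in E$ and $t>0$. The ball $B_r(x)$ is \emph{$t$-reducible} for $E$ if $E\cap B_r(x)$ is covered by countably many charts and countably many balls $B_{r_i}(x_i)$ with
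\[
x_i\in E\cap B_r(x),\qquad\sum_ir_i^t\leq(r/4)^t.
\]
\end{defn}

Any cover of a set by balls can be recentered on that set, at the cost of doubling the radii. We use this repeatedly.

\begin{lem}\label{lem:base}
For $t>n-2$ there is $\delta=\delta(N,t,\eps_0)>0$ such that, for every $E\subset X$, each $\delta$-Euclidean ball centered on $E$ is $t$-reducible for $E$.
\end{lem}
\begin{proof}
Apply Theorem \ref{thm:eps} with $\eps=\min\{\eps_0,\,t-n+2,\,8^{-t}\}$. The resulting radii satisfy $r_i\leq r$. Hence $\sum_i(2r_i)^t\leq2^t\eps r^t\leq(r/4)^t$.
\end{proof}

Fix $k\in\{n-2,n-1\}$ and exponents
\[
k<t_{k+1}<t_k<\dots<t_0.
\]
Let $\delta$ be given by Lemma \ref{lem:base} for $t_{k+1}$. The next proposition is proved by downward induction on the number of Euclidean factors. The gap between two consecutive exponents pays for the scales which pass before a new factor appears.

\begin{prop}\label{prop:induction}
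For $\kappa>0$ and $l\in\{0,\dots,k+1\}$ there is $\tau_l>0$, independent of $X$, with the following property. Let $E\subset X$ and $r^2|K|\leq\tau_l$. Assume that for all $y\in E$ and $s\in(0,r]$:
\begin{enumerate}
\item[(a)] $X_{y,s}$ is $\tau_l$-close to a space whose base point is a pole;
\item[(b)] if $X_{y,s}$ is $\kappa$-close to a space which splits $\R^{k+1}$, then $B_s(y)$ is $\delta$-Euclidean.
\end{enumerate}
If $x\in E$ and $X_{x,r}$ is $\tau_l$-close to a space which splits $\R^l$, then $B_r(x)$ is $t_l$-reducible for $E$.
\end{prop}

\begin{proof}
For $l=k+1$ take $\tau_{k+1}=\kappa$, and use (b) and Lemma \ref{lem:base}. Let $l\leq k$, and assume that $\tau_{l+1}$ has been found. Suppose that no $\tau_l$ works. After rescaling, we obtain $(X_i,E_i,x_i)$ which satisfy the assumptions with $r=1$ and with $1/i$ in place of $\tau_l$, and for which $B_1(x_i)$ is not $t_l$-reducible.

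Along a subsequence, $(X_i,x_i)$ converges to an $\RCD(0,N)$ space $Y$, and $E_i\cap B_3(x_i)$ converges in the Hausdorff sense to a compact set $F\subset Y$. The space $Y$ contains a copy of $\R^l$, so $Y=\R^l\times Z$ by Lemma \ref{lem:rank}. Since limits of rays are rays, (a) shows that every point of $F$ is a pole of $Y$.

\smallskip
\underline{Case 1: $F$ lies in one slice $\R^l\times\{z\}$.} For $\gamma\in(0,1)$, the set $F$ is covered by at most $C(N)\gamma^{-l}$ balls of radius $\gamma$. For large $i$, the set $E_i\cap B_1(x_i)$ is then covered by as many balls of radius $4\gamma$ centered on it. Since $t_l>l$, we can choose $\gamma$ with
\[
C(N)\gamma^{-l}(4\gamma)^{t_l}\leq4^{-t_l}.
\]
So $B_1(x_i)$ is $t_l$-reducible, a contradiction.

\smallskip
\underline{Case 2: The projection of $F$ to $Z$ has diameter $2a>0$.} For each $y=(w,z)\in F$ there is $y'=(w',z')\in F$ with $d_Z(z,z')\geq a$. Since $y'$ is a pole, there is a ray from $y'$ through $y$. Its projection to $Z$ is a ray of positive constant speed from $z'$ through $z$. Hence $z$ is the midpoint of a geodesic of length $2a$, and $Y$ contains a copy of $\R^l\times[-a,a]$ centered at $y$.

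It follows that every limit of $Y_{y_j,s_j}$ with $y_j\in F$ and $s_j\to0$ contains a copy of $\R^{l+1}$. By Lemma \ref{lem:rank}, it splits $\R^{l+1}$. Thus there is $s_0\in(0,1/2)$ such that $Y_{y,s}$ is $(\tau_{l+1}/2)$-close to a space which splits $\R^{l+1}$, for all $y\in F$ and $s\leq s_0$.

By doubling, $E_i\cap B_1(x_i)$ is covered by at most $M=M(N,s_0)$ balls of radius $s_0$ centered on it. Choose $s_1\in(0,s_0)$ with
\begin{equation}\label{eq:s1}
2^{t_l}M\,s_1^{\,t_l-t_{l+1}}\leq4^{-t_l}.
\end{equation}
The interval $[s_1,s_0]$ is compact. So for all large $i$, all $y\in E_i\cap B_3(x_i)$ and all $s\in[s_1,s_0]$, the space $(X_i)_{y,s}$ is $\tau_{l+1}$-close to a space which splits $\R^{l+1}$. Once $1/i\leq\tau_{l+1}$, the induction hypothesis shows that each such ball $B_s(y)$ is $t_{l+1}$-reducible for $E_i$.

Start with the cover by balls of radius $s_0$. Replace every ball of radius at least $s_1$ by the charts and balls which reduce it, and repeat. Radii decrease by a factor of at least $4$ in each generation. So the process stops after finitely many generations, and all centers stay in $B_{1+4s_0/3}(x_i)\subset B_3(x_i)$. The sum of the $t_{l+1}$-th powers of the radii never increases. In the end, $E_i\cap B_1(x_i)$ is covered by countably many charts and by balls of radii $r_j<s_1$ with $\sum_jr_j^{t_{l+1}}\leq M$. By (\ref{eq:s1}),
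\[
\sum_j(2r_j)^{t_l}\leq2^{t_l}s_1^{\,t_l-t_{l+1}}\sum_jr_j^{t_{l+1}}\leq4^{-t_l}.
\]
After recentering, we see that $B_1(x_i)$ is $t_l$-reducible. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t>k$, and choose the exponents above with $t_0=t$. For $j\in\mathbb N$, let $\tau(j)$ be the constant $\tau_0$ of Proposition \ref{prop:induction} for $\kappa=1/j$. For $h\in\mathbb N$ with $|K|/h^2\leq\tau(j)$, let $E_{j,h}$ be the set of $y\in X$ at which (a) and (b) hold for all $s\leq1/h$, with the constants $\tau(j)$ and $1/j$.

We claim that each $x\in\calP_k$ belongs to some $E_{j,h}$. Suppose that for every $j$, condition (b) with $\kappa=1/j$ fails at some scale $s_j\leq1/j$. A subsequence of $X_{x,s_j}$ converges to a tangent cone which splits $\R^{k+1}$, by Lemma \ref{lem:rank}. This cone is $\R^n$, because $x\in\calP_k$. Then $B_{s_j}(x)$ is $\delta$-Euclidean for large $j$ in the subsequence, a contradiction. So (b) holds at all small scales for some $j$. For this $j$, (a) holds at all small scales by compactness, since $x$ is polar. This proves the claim.

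Let $E=E_{j,h}$. Every space splits $\R^0$. So by Proposition \ref{prop:induction} with $l=0$, every ball $B_r(x)$ with $x\in E$ and $r\leq1/h$ is $t$-reducible for $E$. After $q$ generations of reduction, $E\cap B_r(x)$ is covered by countably many charts and by balls with $\sum_ir_i^t\leq(4^{-q}r)^t$. The points which lie in none of the charts of any generation therefore form an $\calH^t$-null set.

Since $X$ is separable, $\calP_k$ is covered by countably many charts and an $\calH^t$-null set. Let $t$ decrease to $k$ along a sequence, and collect all the charts obtained. What remains of $\calP_k$ has dimension at most $k$.
\end{proof}

\begin{cor}\label{cor:polar}
If $X$ is polar, then $\dim_H(X\setminus\calR_n^*)\leq n-1$, $X$ is countably $\calH^n$-rectifiable, $\dim_HX=n$, and $m=\theta\calH^n$. If in addition $\R^n$ is the only tangent cone which splits $\R^{n-1}$, then $\dim_H(X\setminus\calR_n^*)\leq n-2$.
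\end{cor}
\begin{proof}
We have $X=\calP_{n-1}$, and $X=\calP_{n-2}$ under the additional assumption. Charts lie in $\calR_n^*$, so Theorem \ref{thm:main} gives the dimension bounds and the rectifiability. In particular $\calH^n(X\setminus\calR_n^*)=0$. The remaining assertions follow from Theorem \ref{thm:structure}.
\end{proof}

\begin{cor}\label{cor:regular}
For arbitrary $X$, we have $\dim_H(\calR_n\setminus\calR_n^*)\leq n-2$. The set $\calR_n$ is countably $\calH^n$-rectifiable, and $m=\theta\calH^n$ on $\calR_n$. Moreover, a countably $\calH^n$-rectifiable Borel subset of $X$ is $m$-null if and only if it is $\calH^n$-null.
\end{cor}
\begin{proof}
The first two sentences follow in the same way from $\calR_n\subset\calP_{n-2}$. For the last one, it suffices to show that $\calH^n$-almost every point of a rectifiable set $S$ lies in $\calR_n$. By \cite{Kir}, $S$ is covered, up to an $\calH^n$-null set, by bi-Lipschitz images of compact subsets of $\R^n$. At almost every point of such a compact set, the set has density one and the map has a metric differential which is a norm. Every tangent cone of $X$ at the image of such a point contains an $n$-dimensional normed space. By Lemma \ref{lem:rank}, it is $\R^n$.
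\end{proof}

Finally, we show that the density can vanish on a set of dimension $n-2$, even if there is no singular point.

\begin{prop}\label{prop:example}
For every $n\geq3$ there is a compact Ricci limit space $X$ of essential dimension $n$ such that $X=\calR_n$ and $\dim_H(X\setminus\calR_n^*)=n-2$.
\end{prop}
\begin{proof}
By Corollary \ref{cor:regular}, only the lower bound for the dimension needs proof. Taking products with flat tori, it suffices to find a three-dimensional example in which $\theta$ vanishes on a circle.

\smallskip
\underline{Step 1: The construction.} Let $T^2=\R^2/\mathbb Z^2$ and $D=\{|x|<e^{-1}\}\subset T^2$. Choose a smooth function $w\geq1$ on $T^2\setminus\{0\}$ with $w=\log(1/|x|)$ on $D\setminus\{0\}$. Let $\chi_j$ be smooth, concave and nondecreasing, with $\chi_j(t)=t$ for $t\leq j$, and constant for $t\geq j+1$. For large $j$, the function $w_j:=\chi_j(w)$ extends smoothly to $T^2$, is superharmonic on $D$, and equals $w$ outside $D$. Also $w_j$ increases to $w$. On $X:=T^2\times S^1$ put
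\[
g_j:=w_j^4|dx|^2+w_j^2\,dz^2,\qquad m_j:=w_j^4\,dx\,dz=e^{-f}\,\mathrm{vol}_{g_j},\qquad f:=\log w_j.
\]
The metric $\bar g:=w_j^4|dx|^2$ has Gauss curvature $-2\bar\Delta f$. By the warped product formulas, the tensor $\Ric_{g_j}+\Hess f-df\otimes df$ equals
\[
\big(-2\bar\Delta f\;\bar g-2\,df\otimes df\big)-\bar\Delta f\;w_j^2\,dz^2.
\]
On $D$ we have $-\bar\Delta f\geq|df|_{\bar g}^2$, because $w_j$ is superharmonic. So this tensor is nonnegative over $D$. Elsewhere it is bounded and independent of $j$. Hence $(X,g_j,m_j)$ is an $\RCD(K,4)$ space for a fixed $K$. As in \cite{Lott}, it is also the limit as $\lambda\to0$ of the $5$-manifolds $(X\times S^2,\,g_j+\lambda^2e^{-f}g_{S^2})$, which satisfy $\Ric\geq K$ for small $\lambda$.

The distances $d_j$ of $g_j$ increase with $j$ and dominate the flat distance. Let $\Gamma:=\{0\}\times S^1$. Two points at small flat distance $s$ can be joined by moving them radially out of $\{|x|<s\}$ and connecting them outside this set. This path has $g_j$-length at most $Cs\log^2(1/s)$. So $d_j$ converges uniformly to a distance $d$ which induces the usual topology. Moreover $m_j$ increases to the finite measure $m:=w^4dx\,dz$. Thus $(X,d,m)$ is a compact Ricci limit space. Away from $\Gamma$ it is a smooth weighted $3$-manifold.

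\smallskip
\underline{Step 2: Points of $\Gamma$.} Fix $p=(0,z_0)$. For small $s>0$ put $\Lambda:=\log(1/s)$ and $r:=s\Lambda^2$, and use the coordinates $x=s\xi$, $z=z_0+s\Lambda\xi'$. Then
\[
\frac{g_j}{r^2}=\Big(\frac{w_j}{\Lambda}\Big)^4|d\xi|^2+\Big(\frac{w_j}{\Lambda}\Big)^2(d\xi')^2,\qquad
m=\frac{r^3}{\Lambda}\Big(\frac{w}{\Lambda}\Big)^4d\xi\,d\xi',
\]
where $w/\Lambda=1-\Lambda^{-1}\log|\xi|$.

For $j\geq\Lambda$ we have $w_j/\Lambda\geq1-o(1)$ uniformly on bounded sets as $s\to0$. On the other hand, $w/\Lambda\to1$ locally uniformly on $\{\xi\neq0\}$, and $w_j/\Lambda\leq1+\big|\log|\xi|\big|$. The square of the last function is integrable along radial segments. Hence $d/r$ converges to the Euclidean distance uniformly on bounded sets. The lower bound also shows that $d/r$-balls of fixed radius about $p$ stay bounded in these coordinates. Thus $p\in\calR_3$. By dominated convergence,
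\[
\frac{m(B_r(p))}{\omega_3r^3}=\frac{1+o(1)}{\Lambda}\longrightarrow0.
\]
So $\theta=0$ on the circle $\Gamma$.
\end{proof}

\begin{rem}
By the iteration in the proof of Theorem \ref{thm:main}, this example also shows that, for $n\geq3$, the exponent $n-2+\eps$ in Theorem \ref{thm:eps} cannot be replaced by a number less than $n-2$.
\end{rem}

\end{document}
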